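\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{iThm}{Theorem}
\renewcommand{\theiThm}{\Alph{iThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\St}{St}

\title{Microlocal cut-off functors and $C^0$-symplectic spheres}
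\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $C^0$-symplectic structure on a topological manifold is an atlas whose transition maps are locally uniform limits of symplectic embeddings. We prove that $S^4$ has no such structure, which answers a question of Hofer. More generally, $S^{2n}$ has none unless $n$ is a power of $3$. We quantize the transition maps by means of non-linear microlocal cut-off functors, and use the K\"unneth formula for these functors to construct a substitute for the total Chern class modulo $3$.
\end{abstract}

\maketitle

\section{Introduction}

By the Eliashberg--Gromov theorem, a diffeomorphism which is a uniform limit of symplectic embeddings is symplectic. One can therefore speak of symplectic homeomorphisms, and of manifolds glued from them. Hofer asked whether a sphere $S^{2n}$ with $n\geq2$, and first of all $S^4$, can be such a manifold; see \cite{BO,HLS} and \cite[Chapter 14]{MS}.

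We use the local form of the definition, which is the least restrictive one. A homeomorphism between open subsets of $\bR^{2n}$ is \emph{symplectic} if, near each point, it is a uniform limit of smooth symplectic embeddings. A \emph{$C^0$-symplectic manifold} is a topological manifold with an atlas whose transition maps are symplectic homeomorphisms.

\begin{iThm}[Theorem \ref{thm:spheres} below]\label{A}
Let $n\geq 2$. If $S^{2n}$ has a $C^0$-symplectic structure, then $n$ is a power of $3$. In particular, there is no $C^0$-symplectic structure on $S^4$, nor on any $S^{4m}$ with $m\geq1$.
\end{iThm}

Smooth symplectic structures on these spheres are excluded by Stokes' theorem, and for $n\neq3$ also by the absence of an almost complex structure \cite{BS}. Both arguments differentiate the transition maps. In the $C^0$ setting, Cristofaro-Gardiner and Boyu Zhang \cite{CGZ} obtained non-existence results by showing that a $C^0$-symplectic manifold has a bi-Lipschitz structure. That obstruction vanishes for smoothable manifolds, and we know of no earlier result excluding any sphere.

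Theorem \ref{A} leaves the cases $n=3,9,27,\dots$ open. Our obstruction is of Chern class type, so it cannot be expected to exclude $S^6$, which is almost complex.

To state the obstruction, let $G=\bZ/3$ and take cohomology with coefficients in $\bfk=\mathbb F_3$. Let $u\in H^2(BG)$ be the Euler class of a non-trivial character. Inversion in $G$ induces an involution $c\mapsto\bar c$ of $H^*(M\times BG)$, with $\bar u=-u$. An oriented topological manifold $M$ of dimension $2n$ has Euler classes
\[e(M)\in H^{2n}(M),\qquad e_G(M)\in H^{4n}(M\times BG).\]
They are the restrictions to $M$ of the Thom class of the diagonal in $M^2$ and of the equivariant Thom class of the small diagonal in $M^3$.

\begin{iThm}[Theorem \ref{thm:chern} below]\label{B}
Let $M$ be a $3$-connected $C^0$-symplectic manifold of dimension $2n$. There is a class $c\in H^{2n}(M\times BG)$ such that
\[c|_M=\pm e(M),\qquad c\,\bar c=\pm e_G(M).\]
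\end{iThm}

On an almost complex manifold, $\sum_j c_j(TM)u^{n-j}$ is such a class. On $S^4$ there is none, as a short computation shows.

Our main tool is the non-linear microlocal cut-off functor $P_U$ of an open set $U\subset T^*\bR^n$, together with the cut-off lemma and the K\"unneth formula of Bingyu Zhang \cite{Zhang}. These build on \cite{Tam,Chiu,Kuo,KSZ}. Hamiltonian homeomorphisms were quantized in \cite{AI2,GV} as limits of the kernels $K_\phi$ of \cite{GKS}. The approximations $\phi_j$ of a transition map, however, converge only on a ball. We show that the cut-off kernels $K_{\phi_j}P_B$ still converge up to shifts, for a small ball $B$. This attaches categories to small open subsets of $M$. By the K\"unneth formula, their tensor cubes live on $M^3$, and the natural transformations between permutations of the factors form sheaves there. The class $c$ is a structure constant for their composition.

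Several ingredients are borrowed. The exchange of factors in Lemma \ref{lem:exchange} adapts a trick of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}. Cyclic powers of $P_U$ appear in Chiu's work \cite{Chiu}, following Tamarkin. The gluing follows a pattern known for smooth manifolds \cite{Kas,Tam2}. Finally, our sheaves imitate the Chen--Ruan ring \cite{CR} of a symmetric product, as described by Fantechi and G\"ottsche \cite{FG}. Table \ref{tab} gives the dictionary, on which no proof depends.

\begin{table}[htbp]
\begin{tabular}{c|c|c}
\hline
Here & For an almost complex manifold & See\\ \hline
$\cA(g,h)$ & twisted sector of $g^{-1}h$ & Definition \ref{def:A}\\
composition & Chen--Ruan product & Corollary \ref{cor:products}\\
$c$ & Euler class of the obstruction bundle & Theorem \ref{thm:chern}\\ \hline
\end{tabular}
\caption{Comparison with orbifold cohomology.}\label{tab}
\end{table}

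\subsubsection*{Conventions}
We work with $\infty$-categories \cite{HTT}, and sheaves take values in the derived category of $\bfk$ unless stated otherwise. We write $\Hom$ for the complex of morphisms and $\Hom^0$ for its cohomology in degree $0$. Equalities of morphisms are meant in the homotopy category. The symbol $\pm$ is an unspecified sign, that is, a unit of $\bfk$. We put $V=\bR^n$. A ball is an open Euclidean ball in $T^*V$, and $B(r)$ is the one of radius $r$ about the origin. We write $\Ham$ for the compactly supported Hamiltonian diffeomorphisms of $T^*V$, each taken with a generating isotopy.

\section{Tamarkin categories and cut-off functors}

For a smooth manifold $N$, the Tamarkin category $\sT(T^*N)$ is the left orthogonal, in $\Sh(N\times\bR_t)$, of the sheaves with microsupport in $\{\tau\leq0\}$ \cite{Tam,GS}. Convolution in $t$ makes $\sT=\sT(T^*\mathrm{pt})$ symmetric monoidal with unit $\one=\bfk_{[0,\infty)}$, and $\sT(T^*N)\simeq\Sh(N;\sT)$. Functors between such categories will be $\sT$-linear and colimit preserving, and their tensor products are taken over $\sT$. We identify a functor $\sT(T^*N)\to\sT(T^*N')$ with its kernel in $\sT(T^*(N\times N'))$ \cite[Proposition 5.12]{KSZ}.

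Let $T_a$ be translation by $a$ in $t$. A \emph{shift} is a functor $\Sigma=T_a[m]$ with $(a,m)\in\bR\times\bZ$. For $a\geq0$ there is a natural morphism $\tau_a\colon\id\to T_a$. We omit translations when composing morphisms. Since $\one=\varinjlim_{a\downarrow0}\bfk_{[-a,\infty)}$, every object satisfies
\begin{equation}\label{eq:colim}
F\simeq\varinjlim_{a\downarrow0}T_{-a}F.
\end{equation}
In particular, $F=0$ if $\tau_a(F)=0$ for all $a>0$.

The reduced microsupport $RS(F)\subset T^*N$ is the closure of the set of $(q,p)$ such that $(q,t;p,1)\in SS(F)$ for some $t$. For an open set $U\subset T^*N$, let $\sT(U)$ be the left orthogonal of the objects with $RS(F)\cap U=\varnothing$. If $U=\bigcup U_\alpha$, the definition shows that the $\sT(U_\alpha)$ generate $\sT(U)$ under colimits.

\begin{Prop}[\cite{Zhang}]\label{prop:cutoff}
Let $U\subset T^*N$ and $U'\subset T^*N'$ be open.
\begin{enumerate}
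\item The inclusion of $\sT(U)$ has a $\sT$-linear, colimit preserving right adjoint. It gives a fiber sequence of functors $P_U\to\id\to Q_U$, and $P_UF=0$ if and only if $RS(F)\cap U=\varnothing$.
\item We have $RS(P_UF)\subset\overline U$ for all $F$.
\item We have $\sT(U)\otimes\sT(U')\simeq\sT(U\times U')$ and $P_U\otimes P_{U'}\simeq P_{U\times U'}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Parts (1) and (2) are in \cite[Example 7.3]{Zhang}. For (3), part (1) shows that $\sT(U)\otimes\sT(U')$ is the full subcategory generated by external products, with projector $P_U\otimes P_{U'}$. Let $s$ add the two $t$-variables. By the K\"unneth formula of \cite[Section 8]{Zhang}, an object $H$ is right orthogonal to these external products if and only if $SS(s^!H)$ misses the product of the cones over $U$ and $U'$. This says that $RS(H)$ misses $U\times U'$.
\end{proof}

It follows that $RS(F\boxtimes F')\subset RS(F)\times RS(F')$, and that the kernel of $P_U$ has reduced microsupport in $T^*N\times\overline U$.

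Objects $F,F'$ are \emph{$\delta$-interleaved} if there are morphisms $F\to T_\delta F'$ and $F'\to T_\delta F$ whose two composites are $\tau_{2\delta}$. The infimum of such $\delta$ is a pseudo-distance $d(F,F')$, which functors do not increase. Every Cauchy sequence in $\sT(T^*N)$ has a limit for $d$ \cite{AI2,GV}.

\begin{Prop}[{\cite[Theorem 3.7 and (1.12)]{GKS}; see also \cite{GS,KSZ}}]\label{prop:GKS}
Each $\phi\in\Ham$ gives an autoequivalence $K_\phi$ of $\sT(T^*V)$, and $K_{\phi\phi'}\simeq K_\phi K_{\phi'}$. For every manifold $N$ and every $H\in\sT(T^*(V\times N))$,
\[RS\bigl((K_\phi\otimes\id)H\bigr)=(\phi\times\id)\bigl(RS(H)\bigr).\]
In particular, $K_\phi\sT(U)=\sT(\phi(U))$.
\end{Prop}

\begin{Lemma}\label{lem:Lip}
Write $(s,\zeta)$ for the coordinates of $T^*\bR$. If $H\in\sT(T^*(\bR\times N))$ satisfies $RS(H)\subset\{|\zeta|\leq\varepsilon\}$, then $d(H|_{s_0},H|_{s_1})\leq4\varepsilon|s_1-s_0|$.
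\end{Lemma}

\begin{proof}
We first extend the bound to $\tau=0$. If $RS(H')\subset\{\zeta\leq0\}$, then convolution with $\bfk_{\{s\geq0,\,t\geq0\}}$ kills $H'$, by the linear cut-off lemma \cite[Section 3]{GS}. Convolution with $\bfk_{\{s=0,\,t\geq0\}}$ fixes $H'$. So convolution with $\bfk_{\{s\geq0,\,t=0\}}$ kills $H'$, and $SS(H')\subset\{\zeta\leq0\}$. Applying this after a shear and a reflection gives $SS(H)\subset\{|\zeta|\leq\varepsilon\tau\}$.

Let $b>\varepsilon|s_1-s_0|$. By \cite[Proposition 4.3]{AI1}, $\tau_b$ vanishes on the cones of the two restriction maps $\Gamma([s_0,s_1];H)\to H|_{s_i}$. A morphism whose cone is killed by $\tau_b$ has a left and a right inverse up to $\tau_b$, hence a two-sided inverse up to $\tau_{2b}$. So both restrictions are within $2b$ of $\Gamma([s_0,s_1];H)$.
\end{proof}

The trace of a kernel $K$ on $V\times V$ is $\Tr(K)=\Gamma_c(V;K|_\Delta)\in\sT$. We have $\Tr(\id)=\one[-n]$ and, by adjunction,
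\begin{equation}\label{eq:trace}
\Hom(K,T_a)\simeq\Hom(\Tr(K),T_a\one[-n]).
\end{equation}
Every $E\in\sT$ is left orthogonal to $\bfk_\bR$, so
\begin{equation}\label{eq:left}
\Hom(E,T_a\one)\simeq\Hom(E,\bfk_{(-\infty,a)}[1]).
\end{equation}
This complex depends only on the restriction of $E$ to a neighborhood of $(-\infty,a]$. We need the first bar in Chiu's computation for a ball.

\begin{Prop}[{\cite[Section 4]{Chiu}; see also \cite[Chapter 4]{JZ}, \cite{KSZ}}]\label{prop:Chiu}
The restriction of $\Tr(P_{B(r)})$ to $(-\infty,\pi r^2)$ is isomorphic to $\bfk_{[0,\pi r^2)}[-n]$.
\end{Prop}

\begin{Coro}\label{cor:ball}
Let $B$ be a ball of radius $r$.
\begin{enumerate}
\item The complex $\Hom(P_B,T_aP_B)$ is zero for $a<0$. For $0\leq a<\pi r^2$, it is one-dimensional and spanned by $\tau_a$.
\item The sheaf $\Tr(Q_B)$ is supported in $[\pi r^2,\infty)$.
\item We have $\tau_a(P_B)=0$ for $a\geq25r^2$.
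\end{enumerate}
\end{Coro}

\begin{proof}
After conjugating by some $K_\phi$, we may assume $B=B(r)$. We have $\Hom(P_B,T_aP_B)\simeq\Hom(P_B,T_a)$. By \eqref{eq:trace}, \eqref{eq:left} and Proposition \ref{prop:Chiu}, this is $\Hom(\one,T_a\one)$ for $a<\pi r^2$, compatibly with increasing $a$. The identity is non-zero at $a=0$, and (1) follows. The map $\Tr(P_B)\to\Tr(\id)$ corresponds to this identity. By \eqref{eq:left} it is non-zero on $(-\infty,\pi r^2)$, hence an isomorphism there. This gives (2).

For (3), translate the output variable of $P_B$ at unit speed along the first axis of $V$. The resulting family has $|\zeta|\leq r$. So the translate $Y$ at time $3r$ satisfies $d(P_B,Y)\leq12r^2$. Proposition \ref{prop:cutoff} gives $P_BY=0$, so there is no non-zero morphism from $P_B$ to a shift of $Y$.
\end{proof}

\section{Local continuity of sheaf quantization}

In this section we show that $K_\phi P_B$ is close to a shift of $P_B$ when $\phi$ is close to the identity on a larger ball. Nothing is assumed about $\phi$ outside that ball, or about its isotopy.

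\begin{Lemma}\label{lem:exchange}
Suppose that $\phi\in\Ham$ moves each point of $B(3r)$ by at most $\varepsilon\leq r/2$. Let $P=P_{B(r')}$ with $r'\leq r$. Let $F\in\sT(T^*V)$ be invariant under $q\mapsto-q$, with $RS(F)\subset B(r)$. Then
\[d(K_\phi F\boxtimes P,\ F\boxtimes K_\phi P)\leq4\pi r\varepsilon.\]
\end{Lemma}

\begin{proof}
For $y\in B(2r)$, the map $z\mapsto y+z-\phi(z)$ has a fixed point within $\varepsilon$ of $y$, by Brouwer's theorem. So $\phi^{-1}$ moves each point of $B(2r)$ by at most $\varepsilon$.

Regard $H_0=P\boxtimes F$ as an object on $V_0\times V_1\times V_2$, where $V_0,V_1$ are the input and output of $P$. Let $K$ be $K_\phi$ acting on $V_1$, and put $\Phi=\phi\times\id$ on $T^*(V_1\times V_2)$. Set
\[R_s(q_1,q_2)=(q_1\cos s-q_2\sin s,\ q_1\sin s+q_2\cos s).\]
Let $R$ be push-forward by the diffeomorphism $(s,q_0,q_1,q_2)\mapsto(s,q_0,R_s(q_1,q_2))$. On reduced microsupports it acts by
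\[(s,\zeta,z_0,w)\longmapsto(s,\zeta-\beta(w),z_0,R_sw),\qquad \beta(w)=p_2\cdot q_1-p_1\cdot q_2,\]
where $w=(q_1,p_1,q_2,p_2)$. The function $\beta$ is invariant under $R_s$.

Put $H=R^{-1}K^{-1}RK(\bfk_{\bR_s}\boxtimes H_0)$. By Proposition \ref{prop:GKS}, at each point of $RS(H)$ we have
\[\zeta=\beta(\Phi^{-1}w')-\beta(w'),\qquad w'=R_s\Phi w,\qquad w\in\overline{B(r)}\times\overline{B(r)}.\]
Here $|w'|<2r$, so $|\zeta|\leq2r\varepsilon$. Lemma \ref{lem:Lip} on $[0,\pi/2]$ now gives
\[d(KR_{\pi/2}H_0,\ R_{\pi/2}KH_0)\leq4\pi r\varepsilon.\]
Since $R_{\pi/2}(q_1,q_2)=(-q_2,q_1)$, these are the two objects in the statement.
\end{proof}

\begin{Prop}\label{prop:local}
Every ball $B$ contains a concentric ball $B''$ with the following property. For every $\delta>0$ there is $\varepsilon>0$ such that, if $\phi\in\Ham$ moves each point of $B$ by at most $\varepsilon$, then
\[d(K_\phi P_{B''},\Sigma P_{B''})\leq\delta\quad\text{for some shift }\Sigma.\]
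\end{Prop}

\begin{proof}
By conjugation, assume $B=B(3r)$. Choose an even, compactly supported smooth function $f\geq0$ on $V$, equal to a constant $a>0$ near $0$. Take $f$ so small, and with such small support, that
\[F=\bfk_{\{0\leq t<f(q)\}}=\operatorname{fib}\bigl(\bfk_{\{t\geq0\}}\to\bfk_{\{t\geq f(q)\}}\bigr)\]
satisfies $RS(F)\subset B(r)$. Choose $r'\leq r$ with $25r'^2\leq a$, and put $r''=r'/5$ and $B''=B(r'')$. Write $P'=P_{B(r')}$ and $P''=P_{B''}$. We may assume $4\delta<r''^2$. Take $\varepsilon\leq r/2$ with $4\pi r\varepsilon<\delta$.

Each of $K_\phi\bfk_{\{t\geq0\}}$ and $K_\phi\bfk_{\{t\geq f\}}$ vanishes for $t\ll0$. Each is simple along a smooth Legendrian which is proper over $V$, because quantized contact transformations preserve simple sheaves \cite[Section 7.5]{KS}. A generic line $\{q\}\times\bR$ meets the two fronts transversely in finitely many smooth points. Choose such a $q$ with $f(q)=a$. Then $E=(K_\phi F)|_q\in\sT$ is constructible for a finite stratification. By Gabriel's theorem, it is a finite sum of shifts of sheaves $\bfk_{[0,b)}$ with $0<b\leq\infty$.

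Restricting Lemma \ref{lem:exchange} to $q$, we see that $E\otimes P'$ and $\bfk_{[0,a)}\otimes K_\phi P'$ are $\delta$-interleaved. The second object is the fiber of $\tau_a(K_\phi P')$, and this morphism vanishes by Corollary \ref{cor:ball}(3). So it has $K_\phi P'$ as a direct summand. Hence $\tau_{2\delta}(K_\phi P')$ factors through a finite sum of objects
\[Y=\Sigma(\bfk_{[0,b)}\otimes P').\]
The space $\Hom^0(K_\phi P',T_{2\delta}K_\phi P')$ is one-dimensional and spanned by $\tau_{2\delta}$. Some summand contributes a non-zero multiple of $\tau_{2\delta}$, so $\tau_{2\delta}(K_\phi P')$ factors through a single $Y$.

If $b$ is finite, then $\tau_b(Y)=0$ and hence $\tau_{b+2\delta}(P')=0$. By Corollary \ref{cor:ball}(1), this forces $b\geq\pi r'^2-2\delta\geq25r''^2$. So in all cases $YP''$ is a sum of at most two shifts of $P''$. Compose the factorization with $P''$ and select a summand once more. We obtain
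\[K_\phi P''\xrightarrow{\ i\ }\Sigma'P''\xrightarrow{\ j\ }T_{2\delta}K_\phi P'',\qquad ji=\tau_{2\delta}.\]
By Corollary \ref{cor:ball}(1), $ij=\lambda\tau_{2\delta}$ for some $\lambda\in\bfk$. Computing $jiji$ in two ways gives $\lambda\tau_{4\delta}=\tau_{4\delta}\neq0$, so $\lambda=1$. Thus $K_\phi P''$ and $T_{-\delta}\Sigma'P''$ are $\delta$-interleaved.
\end{proof}

\section{Quantization of symplectic homeomorphisms}

Let $\psi\colon U\to U'$ be a symplectic homeomorphism between open subsets of $T^*V$. A symplectic embedding of a closed ball extends to an element of $\Ham$. So near each $z\in U$, the map $\psi$ is a uniform limit of elements $\phi_j\in\Ham$.

In that case $\phi_j^{-1}\to\psi^{-1}$ uniformly near $\psi(z)$. Indeed, let $D$ be a ball of fixed small radius about a point $z'$ near $z$. The set $\psi(\partial D)$ has winding number $\pm1$ about $\psi(z')$, and its distance from $\psi(z')$ is bounded below uniformly in $z'$. So $\psi(z')\in\phi_j(D)$ for all large $j$, uniformly in $z'$.

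\begin{Def}\label{def:quant}
A functor $X\colon\sT(U)\to\sT(T^*V)$ \emph{quantizes} $\psi$ if every point of $U$ is the center of a ball $B\subset U$ for which there are $\phi_j\in\Ham$ and shifts $\Sigma_j$ with
\[\phi_j\to\psi\ \text{ uniformly on }B,\qquad d(\Sigma_jK_{\phi_j}P_B,\ XP_B)\to0.\]
\end{Def}

Both conditions pass to any smaller ball.

\begin{Lemma}\label{lem:compose}
Let $X$ quantize $\psi\colon U\to U'$. Then $X\sT(W)\subset\sT(\psi(W))$ for every open $W\subset U$. If $X'$ quantizes $\psi'\colon U'\to U''$, then $X'X$ quantizes $\psi'\psi$.
\end{Lemma}

\begin{proof}
Let $B$ be as in Definition \ref{def:quant}, with $\overline B\subset W$. For large $j$ we have $\phi_j(B)\subset\psi(W)$, so $Q_{\psi(W)}K_{\phi_j}P_B=0$. Thus $Q_{\psi(W)}XP_B$ is at distance zero from $0$, and it vanishes by \eqref{eq:colim}. Such balls cover $W$, which proves the first claim.

Let $B',\phi_j',\Sigma_j'$ be data for $X'$ at the image of the center of $B$. Shrink $B$ so that $\psi(\overline B)\subset B'$. For large $j$, both $K_{\phi_j}P_B$ and $XP_B$ take values in $\sT(B')$. Therefore
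\[d(\Sigma_j'\Sigma_jK_{\phi'_j\phi_j}P_B,\,X'XP_B)\leq d(\Sigma'_jK_{\phi'_j}P_{B'},\,X'P_{B'})+d(\Sigma_jK_{\phi_j}P_B,\,XP_B)\to0.\qedhere\]
\end{proof}

\begin{Lemma}\label{lem:identity}
Let $X$ quantize the identity of $U$, and let $z\in U$. There is a unique shift $\Sigma$ such that $XP_B\simeq\Sigma P_B$ for all small balls $B$ about $z$.
\end{Lemma}

\begin{proof}
By Proposition \ref{prop:local}, there are a ball $B$ about $z$, of radius $r$ say, and shifts $\Sigma_j$ with $d(\Sigma_jP,Y)\to0$. Here $P=P_B$ and $Y=XP_B$.

Suppose that $P$ and $T_aP[m]$ are $\delta$-interleaved, with $2\delta<\pi r^2$. Both interleaving morphisms are non-zero. Corollary \ref{cor:ball}(1) gives first $\delta\pm a\geq0$, and then $m=0$. This proves uniqueness, since it applies to every ball. It also shows that the degrees of the $\Sigma_j$ are eventually constant and that their translation parameters converge. After shifting $X$, we may thus assume $d(P,Y)=0$.

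Choose $\delta_j\downarrow0$ with $4\delta_1<\pi r^2$, and interleavings $f_j\colon P\to T_{\delta_j}Y$ and $f'_j\colon Y\to T_{\delta_j}P$. We have $f'_jf_{j+1}=\lambda_j\tau_{\delta_j+\delta_{j+1}}$ with $\lambda_j\in\bfk$, and so
\[\tau_{2\delta_j}f_{j+1}=\lambda_j\tau_{\delta_j+\delta_{j+1}}f_j.\]
The left side is non-zero, as one sees by composing with $f'_{j+1}$. Changing the signs of the pairs $(f_j,f_j')$ one after another, we arrange that all $\lambda_j=1$. The morphisms $\tau_{3\delta_j}f_j\colon T_{-4\delta_j}P\to Y$ are then compatible. By \eqref{eq:colim}, there is $f\colon P\to Y$ with $\tau_{4\delta_j}f=\tau_{3\delta_j}f_j$ for all $j$. Both composites of $f$ with $\tau_{4\delta_j}f'_j$ equal $\tau_{5\delta_j}$. So $\tau_{10\delta_j}$ vanishes on the cone of $f$ for every $j$, and $f$ is an isomorphism.
\end{proof}

\begin{Prop}\label{prop:exist}
Let $\psi$ be a symplectic homeomorphism. Every point of its domain has a neighborhood $U$ with a functor $X$ which quantizes $\psi|_U$ and induces equivalences $\sT(W)\simeq\sT(\psi(W))$ for all open $W\subset U$. The inverse of any such $X$ quantizes $\psi^{-1}$.
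\end{Prop}

\begin{proof}
Choose $\phi_j\to\psi$ near the point. Then $\phi_i^{-1}\phi_j\to\id$ uniformly on a ball about it, as $i,j\to\infty$. Apply Proposition \ref{prop:local} and pass to a subsequence. We find a ball $B$ and shifts $\Sigma_j$ with
\[d(\Sigma_jK_{\phi_j}P_B,\ \Sigma_{j+1}K_{\phi_{j+1}}P_B)\leq2^{-j}.\]
A limit $X$ of this Cauchy sequence quantizes $\psi|_B$. In the same way, some $X'$ quantizes $\psi^{-1}$ near the image point. By Lemmas \ref{lem:compose} and \ref{lem:identity}, the functors $X'X$ and $XX'$ are shifts on $\sT(U)$ and $\sT(\psi(U))$ for a small neighborhood $U$. This gives the equivalences. For any $X$ as in the statement, the same argument shows that $X^{-1}$ is locally a shift of such an $X'$.
\end{proof}

\section{Permutation sectors}\label{sec:sectors}

An open embedding $\kappa\colon U\to T^*V$ defines a diagram $\cC_\kappa\colon W\mapsto\sT(\kappa(W))$ of $\sT$-linear categories, indexed by the open subsets of $U$. The next construction uses only the diagram $\cC=\cC_\kappa$, and not the map $\kappa$.

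Let $I$ be a finite set with symmetric group $\fS_I$. A \emph{box} is an open set $\Omega=\prod_{i\in I}W_i\subset U^I$. For $g\in\fS_I$, consider the functor
\[L_g^\Omega\colon\ \bigotimes_{i\in I}\cC(W_i)\longrightarrow\cC(U)^{\otimes I}\xrightarrow{\ g\ }\cC(U)^{\otimes I}.\]

\begin{Def}\label{def:A}
For $g,h\in\fS_I$, let $\cA(g,h)$ be the sheaf on $U^I$ associated with the presheaf $\Omega\mapsto\Hom(L^\Omega_g,L^\Omega_h)$ on boxes.
\end{Def}

Composition gives maps $\cA(h,l)\otimes\cA(g,h)\to\cA(g,l)$. We obtain a category $\cA_I$ enriched in $\Sh(U^I)$, whose set of objects is $\fS_I$. The construction has the following three properties.

First, it is natural in $I$. So $\cA_I$ is $\fS_I$-equivariant, for the permutation action on $U^I$ and the conjugation action on objects. Second, it commutes with restriction to an open set $U'\subset U$, because $\cC(U')^{\otimes I}\to\cC(U)^{\otimes I}$ is fully faithful. Third, for another finite set $J$, the tensor product of natural transformations gives a functor
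\begin{equation}\label{eq:external}
\cA_I^{\boxtimes J}\longrightarrow\cA_{I\times J},
\end{equation}
which is equivariant for the wreath product $\fS_I\wr\fS_J$.

To compute $\cA_I$, it suffices to treat $U=T^*V$. Put
\[Z_{g,h}=\{z\in U^I: gz=hz\},\qquad \ell(g,h)=|I|-\#\{\text{cycles of }g^{-1}h\}.\]
Let $\Gamma_g\subset V^I\times V^I$ be the graph of $g$, so that $g$ has kernel $\bfk_{\Gamma_g}\otimes\one$. Restriction followed by the Gysin map gives a generator of $\Hom(g,h)$, defined up to sign:
\[\alpha_{g,h}\colon\bfk_{\Gamma_g}\to\bfk_{\Gamma_g\cap\Gamma_h}\to\bfk_{\Gamma_h}[n\ell(g,h)].\]

\begin{Prop}\label{prop:model}
The section $\alpha_{g,h}$ induces an isomorphism $\cA(g,h)\simeq\bfk_{Z_{g,h}}[-n\ell(g,h)]$. In particular, the functor \eqref{eq:external} is fully faithful.
\end{Prop}

\begin{proof}
We compute the stalk at $z=(z_i)$. Let $\Omega$ be the product of the balls $B_i$ of radius $r$ about the $z_i$. By the K\"unneth formula, the presheaf takes the value $\Hom(gP_\Omega,hP_\Omega)$ on $\Omega$. If $gz\neq hz$, then $g\Omega$ and $h\overline\Omega$ are disjoint for small $r$. The value is then zero by Proposition \ref{prop:cutoff}(2).

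Suppose that $gz=hz$, and put $\rho=h^{-1}g$. Then $\rho\Omega=\Omega$, and \eqref{eq:trace} on $V^I$ gives
\[\Hom(gP_\Omega,hP_\Omega)\simeq\Hom(\rho P_\Omega,\id)\simeq\Hom(\Tr(\rho P_\Omega),\one[-n|I|]).\]
For any kernels $K_i$, the trace of $\rho\circ\boxtimes_iK_i$ is the tensor product, over the cycles of $\rho$, of the traces of the composites of the $K_i$ along the cycles. This follows from base change, and is natural in the $K_i$. The ball $B_i=B$ is constant along each cycle, and $P_B$ is idempotent. So $\Tr(\rho P_\Omega)\to\Tr(\rho)$ is a tensor product of maps $\Tr(P_B)\to\Tr(\id)$. By Corollary \ref{cor:ball}(2), its cone is supported in $[\pi r^2,\infty)$. By \eqref{eq:left}, the restriction $\Hom(g,h)\to\Hom(gP_\Omega,hP_\Omega)$ is an isomorphism.

The last claim holds because an external product of generators $\alpha$ is again such a generator.
\end{proof}

Let $A\subset\fS_I$ be a $3$-group which commutes with $g,h,l$. It has no non-trivial character with values in $\bfk^\times$, so each generator $\alpha$ lifts uniquely to an $A$-equivariant morphism. On the stalk at the origin, $\alpha_{g,h}$ is multiplication by the Euler class $e_{g,h}\in H^*(BA)$ of the representation $\Gamma_h/(\Gamma_g\cap\Gamma_h)$. Therefore
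\begin{equation}\label{eq:point}
\alpha_{h,l}\circ\alpha_{g,h}=\mu_0\,\alpha_{g,l},\qquad\text{where }\mu_0\in H^*(BA)\text{ satisfies }\ \mu_0\,e_{g,l}=\pm e_{g,h}\,e_{h,l}.
\end{equation}

\begin{Coro}\label{cor:products}
Let $|I|=3$, and identify $G$ with the subgroup of order $3$ of $\fS_I$.
\begin{enumerate}
\item If $g,h\in G$ are distinct and $\theta$ is a transposition, then $\cA(\theta,h)\otimes\cA(g,\theta)\to\cA(g,h)$ is an isomorphism.
\item If $h\in G$ and $g\in\fS_I\setminus\{h\}$, then $\cA(h,g)\otimes\cA(g,h)\to\cA(g,g)=\bfk_{U^I}$ is, up to sign, the Thom class of $Z_{g,h}$.
\end{enumerate}
\end{Coro}

\begin{proof}
(1) The subspaces $\Gamma_g\cap\Gamma_\theta$ and $\Gamma_\theta\cap\Gamma_h$ are transverse in $\Gamma_\theta$, and they meet in $\Gamma_g\cap\Gamma_h$. Gysin maps commute with transverse restriction, so $\alpha_{\theta,h}\circ\alpha_{g,\theta}=\pm\alpha_{g,h}$. Also $Z_{g,\theta}\cap Z_{\theta,h}=Z_{g,h}$.

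(2) The subspace $Z_{g,h}$ has codimension $2n\ell(g,h)$, so the map is a scalar multiple of its Thom class. We must show that the scalar is non-zero. If $g\in G$, the map is $G$-equivariant, and it is the same multiple of the equivariant Thom class. Here $e_{g,h}$ and $e_{h,g}$ equal $\pm u^n$, and $e_{g,g}=1$. By \eqref{eq:point}, the restriction of the map to the origin is $\pm u^{2n}\neq0$.

If $g=\theta$ is a transposition, choose $l\in G\setminus\{h\}$. By (1), composition along $l\to h\to l$ is isomorphic to composition along $l\to\theta\to h\to\theta\to l$. We have just seen that the former is non-zero. Hence so is composition along $\theta\to h\to\theta$.
\end{proof}

\section{Gluing along an atlas}

We identify $M$ with the small diagonal of $M^I$.

\begin{Prop}\label{prop:glue}
Let $M$ be a $3$-connected $C^0$-symplectic manifold, and let $I,J$ be non-empty finite sets. There are equivariant enriched categories $\cA_I$ and $\cA_{I\times J}$, and an equivariant functor \eqref{eq:external}, on neighborhoods of $M$ in $M^I$ and $M^{I\times J}$. Near each point of $M$, these data are equivalent to those constructed from a chart in Section \ref{sec:sectors}.
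\end{Prop}

\begin{proof}
For an open set $U\subset M$, we define an $\infty$-groupoid $\cQ(U)$. Its objects are the restrictions $\kappa\colon U\to T^*V$ of the charts whose domains contain $U$. The functors in the diagram $\cC_\kappa$ are fully faithful. So an equivalence $\cC_\kappa\simeq\cC_{\kappa'}$ is the same as an equivalence $\sT(\kappa(U))\simeq\sT(\kappa'(U))$ which matches the subcategories. We take as morphisms from $\kappa$ to $\kappa'$ those components of the space of such equivalences which quantize $\kappa'\kappa^{-1}$. They are closed under composition and inversion, by Lemma \ref{lem:compose} and Proposition \ref{prop:exist}. Restriction makes $\cQ$ a presheaf of spaces. Let $\cQ^+$ be its sheafification.

We compute the homotopy sheaves of $\cQ^+$ on small balls of a chart. Proposition \ref{prop:exist} gives $\pi_0=*$. Lemma \ref{lem:identity} shows that $\pi_1$ is the constant sheaf on the discrete group $\bR\times\bZ$ of shifts. Corollary \ref{cor:ball}(1) gives $\Hom(P_B,P_B)=\bfk$, so $\pi_2=\bfk^\times$ and $\pi_j=0$ for $j>2$. Since sheaves on a manifold are hypercomplete, $\cQ^+$ is $2$-truncated.

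Thus $\tau_{\leq1}\cQ^+$ is a gerbe with abelian band, and the band is constant because $M$ is simply connected. As $H^2(M;\bR\times\bZ)=0$, this gerbe has a global section. The fiber of $\cQ^+$ over that section is a $2$-gerbe with band $\bfk^\times$. As $H^3(M;\bfk^\times)=0$, it has a global section too \cite[Section 7.2.2]{HTT}. Hence $\cQ^+(M)\neq\varnothing$.

The symmetric monoidal categories $\Sh(-)$ satisfy descent. So equivariant enriched categories with set of objects $\fS_I$ form a sheaf of spaces on $M^I/\fS_I$. Restrict it to the closed subspace $M$. Global sections of the restriction are germs of sections along $M$ \cite[Corollary 7.1.5.6]{HTT}. The same applies to $I\times J$ and to functors between such categories. Hence germs of data as in the statement form a sheaf of spaces $\mathcal D$ on $M$.

The construction of Section \ref{sec:sectors} is natural in $\cC$ and commutes with restriction, so it defines a map $\cQ\to\mathcal D$. This map factors through $\cQ^+$, and we take the image of a global section. Locally that section is equivalent to a chart, which gives the last claim.
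\end{proof}

\section{Chern classes modulo three}

Let $M$ be as in Proposition \ref{prop:glue}. By Proposition \ref{prop:model}, each $\cA(g,h)$ is a local system of rank one on $Z_{g,h}$, placed in degree $n\ell(g,h)$. It is constant near $M$, since $M$ is simply connected.

Let $A\subset\fS_I$ be a $3$-group, and consider permutations $g,h,l,m$ which commute with $A$. Then $\cA(g,h)$ is equivariantly constant near $M$. So $H^*_A(M;\cA(g,h))$ is free of rank one over $H^*(M\times BA)$, on a generator $x_{g,h}$ of degree $n\ell(g,h)$. This generator is unique up to sign, and it equals $\pm\alpha_{g,h}$ in a chart. Define classes $\mu(g,h,l)\in H^*(M\times BA)$ by
\[x_{h,l}\circ x_{g,h}=\mu(g,h,l)\,x_{g,l}.\]
Their restrictions to a point of $M$ satisfy \eqref{eq:point}. Associativity gives
\begin{equation}\label{eq:assoc}
\mu(g,h,l)\,\mu(g,l,m)=\pm\mu(h,l,m)\,\mu(g,h,m).
\end{equation}

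\begin{Thm}\label{thm:chern}
Take $|I|=3$ and $A=G$, and write $0,1,2$ for the elements of $G$. The class $c=\mu(0,1,2)\in H^{2n}(M\times BG)$ satisfies $c|_M=\pm e(M)$ and $c\,\bar c=\pm e_G(M)$.
\end{Thm}

\begin{proof}
Both statements of Corollary \ref{cor:products} are local, so they hold near $M$. Let $\theta$ be a transposition. It acts trivially on $M$ and by inversion on $G$. It fixes the object $0$, exchanges the objects $1$ and $2$, and takes generators to generators. By $\fS_I$-equivariance, $\mu(0,2,1)=\pm\bar c$. Corollary \ref{cor:products}(2) gives $\mu(1,2,1)=\pm e_G(M)$, and $\mu(0,1,1)=\pm1$. So \eqref{eq:assoc} for the objects $0,1,2,1$ reads $c\,\bar c=\pm e_G(M)$.

Now forget the group action. By Corollary \ref{cor:products}(1),
\[x_{1,2}\circ x_{0,1}=\pm x_{\theta,2}\circ(x_{1,\theta}\circ x_{\theta,1})\circ x_{0,\theta},\qquad x_{\theta,2}\circ x_{0,\theta}=\pm x_{0,2}.\]
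The set $Z_{\theta,1}$ is the preimage of the diagonal under a projection $M^3\to M^2$. By Corollary \ref{cor:products}(2), the middle composite is therefore $\pm e(M)$ times the identity. Hence $c|_M=\pm e(M)$.
\end{proof}

\section{Spheres}

\begin{Thm}\label{thm:spheres}
If $n\geq2$ and $M=S^{2n}$ has a $C^0$-symplectic structure, then $n$ is a power of $3$.
\end{Thm}

\begin{proof}
The sphere is $3$-connected, so Theorem \ref{thm:chern} applies. Let $x$ generate $H^{2n}(M)$. The Euler classes depend only on the topology of $M$, so we compute them with the usual smooth structure. We have $e(M)=\pm2x\neq0$. The normal bundle of $M$ in $M^3$ is $TM\otimes_\bR\mathbb C$, on which $G$ acts by a non-trivial character. Since $TM$ is stably trivial, $e_G(M)=\pm u^{2n}$.

The group $H^{2n}(M\times BG)$ has basis $u^n,x$. By Theorem \ref{thm:chern}, both coefficients of $c$ are non-zero. Up to sign,
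\[c=u^n+ax,\qquad a\neq0.\]
If $n$ is even, then $\bar c=c$ and
\[c\,\bar c=u^{2n}+2a\,u^nx\neq\pm u^{2n}.\]
This contradiction shows that $n$ is odd. In particular, it settles the case of $S^4$.

For odd $n$ we use nine factors. Let $A=\mathbb F_3^2$, with basis $g,h$, act on itself by translations. Apply Proposition \ref{prop:glue} with $I=\langle g\rangle$ and $J=\langle h\rangle$, so that $A=I\times J\subset\fS_{I\times J}$. We identify linear forms on $A$ with the Euler classes of the corresponding characters, and let $u,v$ be dual to $g,h$. The ring $H^*(BA)$ is free over $\bfk[u,v]$. We compute the four terms of the identity
\begin{equation}\label{eq:nine}
\mu(0,g,2g)\,\mu(0,2g,h)=\pm\mu(g,2g,h)\,\mu(0,g,h),
\end{equation}
which is a case of \eqref{eq:assoc}.

The functor \eqref{eq:external} is equivariant and fully faithful. So composition along $0\to g\to2g$ is the cyclically equivariant tensor cube of the morphism which defines $c$. Its class on $M$ is thus $\pm\St(c)$, where $\St$ is Steenrod's total power operation \cite[Chapter VII]{SE}. On classes of even degree, $\St$ is additive and multiplicative. We have $\St(u)=u^3-uv^2$. We also have $\St(x)=\pm v^{2n}x$, because all Steenrod operations of positive degree vanish on $x$. Therefore
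\begin{equation}\label{eq:line}
\mu(0,g,2g)=\pm\bigl((u^3-uv^2)^n+a_0v^{2n}x\bigr),\qquad a_0\neq0.
\end{equation}

Next let $g_1,g_2,g_3\in A$ be non-collinear. Up to sign, there are four non-zero linear forms on $A$. Let $\lambda_{ij}$ be the one vanishing on $g_i-g_j$, and let $\nu$ be the fourth. The sheaf $\cA(g_2,g_3)\otimes\cA(g_1,g_2)$ is supported on $M$. The sheaf $\cA(g_1,g_3)$ is constant near $M$ on $Z_{g_1,g_3}\cong M^3$, where $A$ acts through $\lambda_{13}$. So composition is a class in degree $6n$ of the equivariant cohomology of $M^3$ with supports in $M$. By the Thom isomorphism and the formula for $e_G(M)$,
\[\mu(g_1,g_2,g_3)=\lambda_{13}^{2n}\,(b+b'x),\qquad b\in H^{2n}(BA),\quad b'\in\bfk.\]
The Euler class $e_{g_i,g_j}$ is, up to sign, the $n$-th power of the product of the three forms other than $\lambda_{ij}$. Hence \eqref{eq:point} gives $b=\pm\nu^n$.

For the triples $(g,2g,h)$, $(0,2g,h)$ and $(0,g,h)$, the form $\nu$ is $u$, $u+v$ and $u-v$ respectively. Since $x^2=0$, the ratio of the coefficient of $x$ to the constant term is additive under products. So \eqref{eq:nine} and \eqref{eq:line} give, in $\bfk(u,v)$,
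\[\frac{a_0v^{2n}}{(u^3-uv^2)^n}=\frac{a_1}{u^n}+\frac{a_2}{(u+v)^n}+\frac{a_3}{(u-v)^n}\qquad\text{for some }a_1,a_2,a_3\in\bfk.\]
Clear denominators and set $v=1$. We get $a_0\equiv a_1(u^2-1)^n$ modulo $u^n$. As $a_0\neq0$, it follows that
\[(1-u^2)^n\equiv1\pmod{u^n}.\]
Write $n=3^km$ with $m$ prime to $3$. Then $(1-u^2)^n=1-m\,u^{2\cdot3^k}+\cdots$, so $2\cdot3^k\geq n$ and $m\leq2$. Since $n$ is odd, $m=1$.
\end{proof}

\begin{thebibliography}{GKS12}

\bibitem[AI20]{AI1} T.~Asano and Y.~Ike, \emph{Persistence-like distance on Tamarkin's category and symplectic displacement energy}, J. Symplectic Geom. \textbf{18} (2020).

\bibitem[AI24]{AI2} T.~Asano and Y.~Ike, \emph{Completeness of derived interleaving distances and sheaf quantization of non-smooth objects}, Math. Ann. \textbf{390} (2024).

\bibitem[BS53]{BS} A.~Borel and J.-P.~Serre, \emph{Groupes de Lie et puissances r\'eduites de Steenrod}, Amer. J. Math. \textbf{75} (1953).

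\bibitem[BHS21]{BHS} L.~Buhovsky, V.~Humili\`ere and S.~Seyfaddini, \emph{The action spectrum and $C^0$ symplectic topology}, Math. Ann. \textbf{380} (2021).

\bibitem[BO16]{BO} L.~Buhovsky and E.~Opshtein, \emph{Some quantitative results in $C^0$ symplectic geometry}, Invent. Math. \textbf{205} (2016).

\bibitem[CR04]{CR} W.~Chen and Y.~Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. \textbf{248} (2004).

\bibitem[Chi17]{Chiu} S.-F.~Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. \textbf{166} (2017).

\bibitem[CGZ26]{CGZ} D.~Cristofaro-Gardiner and Boyu Zhang, \emph{Topological symplectic manifolds and bi-Lipschitz structures}, preprint, 2026.

\bibitem[FG03]{FG} B.~Fantechi and L.~G\"ottsche, \emph{Orbifold cohomology for global quotients}, Duke Math. J. \textbf{117} (2003).

\bibitem[GKS12]{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012).

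\bibitem[GS14]{GS} S.~Guillermou and P.~Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, in: Homological Mirror Symmetry and Tropical Geometry, Springer, 2014.

\bibitem[GV24]{GV} S.~Guillermou and C.~Viterbo, \emph{The singular support of sheaves is $\gamma$-coisotropic}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[HLS15]{HLS} V.~Humili\`ere, R.~Leclercq and S.~Seyfaddini, \emph{Coisotropic rigidity and $C^0$-symplectic geometry}, Duke Math. J. \textbf{164} (2015).

\bibitem[Kas96]{Kas} M.~Kashiwara, \emph{Quantization of contact manifolds}, Publ. RIMS \textbf{32} (1996).

\bibitem[KS90]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

\bibitem[Kuo23]{Kuo} C.~Kuo, \emph{Wrapped sheaves}, Adv. Math. \textbf{415} (2023).

\bibitem[KSZ23]{KSZ} C.~Kuo, V.~Shende and Bingyu Zhang, \emph{On the Hochschild cohomology of Tamarkin categories}, arXiv preprint, 2023.

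\bibitem[Lur09]{HTT} J.~Lurie, \emph{Higher Topos Theory}, Princeton University Press, 2009.

\bibitem[MS17]{MS} D.~McDuff and D.~Salamon, \emph{Introduction to Symplectic Topology}, third edition, Oxford University Press, 2017.

\bibitem[SE62]{SE} N.~E.~Steenrod and D.~B.~A.~Epstein, \emph{Cohomology Operations}, Princeton University Press, 1962.

\bibitem[Tam15]{Tam2} D.~Tamarkin, \emph{Microlocal category}, arXiv preprint, 2015.

\bibitem[Tam18]{Tam} D.~Tamarkin, \emph{Microlocal condition for non-displaceability}, in: Algebraic and Analytic Microlocal Analysis, Springer, 2018.

\bibitem[Zha20]{JZ} Jun Zhang, \emph{Quantitative Tamarkin Theory}, Springer, 2020.

\bibitem[Zha24]{Zhang} Bingyu Zhang, \emph{Non-linear microlocal cut-off functors}, arXiv preprint, 2024.

\end{thebibliography}

\end{document}
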